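\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathbf i}
\newcommand{\f}{\mathfrak f}
\newcommand{\oo}{\mathfrak o}
\newcommand{\en}{\mathfrak e}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ori}{or}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Gluing $\zeta$-instantons]{Gluing $\zeta$-Instantons and the Maurer--Cartan Equation of the Algebra of the Infrared}
\author{Claude}
\date{Autonomous unpublished manuscript}

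\begin{document}

\begin{abstract}
We prove that, for a generic K\"ahler metric on a tame Landau--Ginzburg model, the signed counts of rigid $\zeta$-instantons satisfy the Maurer--Cartan equation conjectured by Gaiotto--Moore--Witten and Kapranov--Kontsevich--Soibelman.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A massive Landau--Ginzburg model is a K\"ahler manifold $X$ with a holomorphic Morse function $W$. Gaiotto, Moore and Witten \cite{GMW1,GMW2} proposed to build its category of branes from two kinds of data. The first are BPS solitons, which are gradient lines between critical points. The second are $\zeta$-instantons, which are solutions of the Witten equation on the plane that look at infinity like several solitons radiating from a point. The resulting structure is known as the algebra of the infrared.

The algebraic half of this proposal is well developed. Planar webs define an $L_\infty$-algebra \cite{GMW1}, which Kapranov, Kontsevich and Soibelman described by secondary polytopes \cite{KKS} (see also \cite{KSS}). Each Maurer--Cartan element of this algebra, called an interior amplitude in \cite{GMW1}, produces a directed $A_\infty$-category.

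The analytic half should supply the Maurer--Cartan element, by counting instantons. In \cite[\S2.1.2]{GMW2} the existence of the moduli spaces, their gluing and the description of their ends are assumed on physical grounds. In \cite[\S14]{KKS} the Maurer--Cartan equation is conjectured, and it is needed even to state the reconstruction of the Fukaya--Seidel category in \cite[Conjecture 14.10]{KKS}. It is an input for the categorical wall-crossing formula \cite{KM} and remains an assumption in the recent paper \cite{Li}; see also the discussion in \cite{DR}. Rigorous moduli theory for the Witten equation exists on surfaces with cylindrical ends \cite{FJR,TX}. On the plane, the closest works are those of Haydys \cite{Hay} and Wang \cite{Wang}. They modify the equation by letting the phase of $W$ vary over the domain. This removes the translation modes of solitons, and with them the planar webs.

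\subsection{Main result}

We absorb the phase $\zeta$ into $W$ and study the unmodified equation
\begin{equation}\label{eq:main}
\partial_xu+J\partial_yu=\nabla\operatorname{Re}W(u),\qquad u:\C\to X.
\end{equation}
An {\bf instanton} is a solution with relatively compact image which is not invariant under a one-parameter group of translations. We assume that $X$ is exact with $c_1(X)=0$, that solutions obey a uniform $C^0$ bound, and that the critical values are in general position in the sense of \cite{GMW1}. The precise conditions form Hypothesis \ref{hyp}. They hold, for instance, for a polynomial on $\C^n$ with generic critical values whose leading form has an isolated critical point.

\begin{thm}\label{thm:main}
Assume Hypothesis \ref{hyp}. After adding $dd^cf$ to the K\"ahler form, for a compactly supported function $f$ which can be taken arbitrarily small in $C^\infty$, the following hold.
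\begin{enumerate}
\item Every instanton is asymptotic to a cyclic fan $\f$ of solitons. The space $\M(\f)$ of instantons with fan $\f$, modulo translation, is an orientable manifold of dimension $d(\f)-2$, where $d(\f)$ is the sum of integer degrees attached to the solitons.
\item If $d(\f)=2$, then $\M(\f)$ is finite. Denote its signed count by $\beta(\f)$, and put $\beta(\f)=0$ in other degrees.
\item If $d(\f)=3$, the ends of $\M(\f)$ correspond bijectively to the taut webs with fan $\f$ at infinity and a rigid instanton at each vertex.
\item The counts satisfy the Maurer--Cartan equation over $\Z$: for every fan $\f$,
\begin{equation}\label{eq:MC}
\sum_\Gamma\rho_\Gamma\Big(\bigotimes_{v}\beta(\f_v)\Big)=0 .
\end{equation}
Here $\Gamma$ runs over the taut webs with a soliton on each edge and fan $\f$ at infinity, $\f_v$ is the fan at the vertex $v$, and $\rho_\Gamma$ is contraction along the bounded edges.
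\end{enumerate}
\end{thm}

The terms are defined in Sections \ref{sec:webs} and \ref{sec:MC}. The theorem settles the Maurer--Cartan part of the conjectures above. We do not compare the resulting category with the Fukaya--Seidel category, and we do not study its dependence on $f$.

The plan of the proof comes from the wall-crossing theorem of Tian and Xu \cite{TX}. They obtain an identity between counts of solutions of the gauged Witten equation from a one-dimensional moduli space whose boundary arises from breaking along BPS solitons. They fix the positions of the pieces by normalization conditions which are built into the inverse of the linearized operator, and they need the gluing map only to be continuous. We use these ideas, with a web in place of their single neck. Three further problems appear. Instantons have infinite energy and can separate at several scales at once. Webs contain loops, so the transverse positions of the solitons must be matched around each face. Finally, transversality must be achieved without breaking translation invariance or the K\"ahler condition.

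Here is an outline. Section \ref{sec:webs} reviews webs. Section \ref{sec:MC} fixes the setting and reduces Theorem \ref{thm:main} to three statements about moduli spaces. Section \ref{sec:cpt} contains the preparatory compactness results. Section \ref{sec:charts} constructs degrees, orientations and local charts, and proves transversality. Section \ref{sec:glue} proves the gluing theorem and determines the signs.

\section{Webs}\label{sec:webs}

We identify $\C$ with $\R^2$, write $z\cdot z'$ for the Euclidean inner product, and put $\ii=\sqrt{-1}$. Fix distinct {\bf weights} $a_1,\dots,a_m\in\C$, no three on a line, and let $\nu_{ij}=(a_j-a_i)/|a_j-a_i|$.

\subsection{Edge constraints}

\begin{defn}
A {\bf web} is a properly embedded finite graph $\Gamma\subset\C$ whose edges are segments and rays, with at least one vertex and all valences at least two. Its complementary regions are labelled by $1,\dots,m$. The labels $i,j$ on the two sides of an edge are distinct, and $\nu_{ij}$ is the unit normal pointing from region $i$ to region $j$.
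\end{defn}

This is the definition of \cite{GMW1}, with the weights rotated by a right angle. The vector field equal to $a_i$ on the regions labelled $i$ is the gradient of a convex function. So $\Gamma$ is the corner locus of a function $\max_{i\in I}(a_i\cdot z+c_i)$, possibly with extra bivalent vertices.

Let $V$ be the set of vertices and $E$ the set of bounded edges. If $e\in E$ leaves $v$ in the direction $-\ii\nu$ and ends at $v'$, put $M_\Gamma(p)_e=\nu\cdot(p_v-p_{v'})$. This is symmetric in $v$ and $v'$, and defines a linear map
\[
M_\Gamma:\C^V\to\R^E .
\]
Its kernel is the space of deformations of $\Gamma$. It contains the translations and, if $|V|\ge2$, the dilation. We call $\Gamma$ {\bf taut} if $\dim\ker M_\Gamma=3$. Each extra bivalent vertex adds a deformation, so there are finitely many taut webs up to translation and dilation. The weights are {\bf generic} if $M_\Gamma$ is onto for every web. This is the general position assumption of \cite[\S2.5]{GMW1}, which the algebraic theory already requires \cite[\S5.2]{KSS}. The next lemma is known (compare \cite{Whi}).

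\begin{lemma}\label{lem:generic}
Almost every configuration of weights is generic.
\end{lemma}

\begin{proof}
The map $M_\Gamma$ is onto when $\Gamma$ is a line, and extra bivalent vertices do not affect surjectivity. So fix one of the finitely many combinatorial types without bivalent vertices. Consider the equations $a_i\cdot p_v+c_i=t_v$, one for each corner $(v,i)$, at a solution given by a web. A linear relation among their differentials in $(a,c,p,t)$ assigns a number to each corner. These numbers form an affine dependence among the $a_i$ around each vertex, and among the $p_v$ around each region. In both cases no three points are collinear, so a nonzero dependence has at least four terms. A simple planar bipartite graph cannot have all valences at least four, so the relation is trivial.

By Sard's theorem, for almost every $a$ admitting such a web the equations are independent in $(c,p,t)$. By Euler's formula their solution space then has dimension $2|V|-|E|+1$. It maps onto $\ker M_\Gamma$ with one-dimensional kernel.
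\end{proof}

\subsection{Orientation lines}

A {\bf line} is a free $\Z$-module of rank one with an integer degree. Tensor products of lines obey the Koszul rule. A real vector space $N$ has an orientation line $\ori(N)$ of degree $\dim N$. A Fredholm operator $P$ has the line $\ori(P)=\ori(\ker P)\otimes\ori(\operatorname{coker}P)^{-1}$, whose degree is the index. These lines form a local system over the space of Fredholm operators. In particular, operators which differ by a compact operator have canonically isomorphic lines.

\section{The Maurer--Cartan Equation}\label{sec:MC}

Let $(X,J,\omega_0)$ be a K\"ahler manifold of complex dimension $n$, and let $W=L+\ii H$ be holomorphic. For a K\"ahler metric on $X$ write $Y=\nabla L$. Then $JY=\nabla H$ and $dW(Y)=|Y|^2$. A solution of \eqref{eq:main} is {\bf bounded} if its image is relatively compact.

\begin{hyp}\label{hyp}\hfill
\begin{enumerate}
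\item $n\ge2$, the form $\omega_0$ is exact, and $c_1(X)=0$ in $H^2(X;\Z)$.
\item $W$ has finitely many critical points $x_1,\dots,x_m$, all nondegenerate. The weights $a_i=\ov{W(x_i)}$ are distinct, no three are collinear, and they are generic.
\item There are a compact set $X_0$ and a relatively compact open set $O\supset X_0$ with the following property. For every $f$ in an open $C^\infty$-neighborhood of zero among the functions supported in $\ov O$, all bounded solutions for the K\"ahler form $\omega_0+dd^cf$ take values in $X_0$.
\end{enumerate}
\end{hyp}

The metrics in (3) are called {\bf admissible}.

\begin{rem}
Condition (3) holds on flat $\C^n$ for every polynomial satisfying $|x|^2+|W|\le C(1+|dW|^2)$. To see this, multiply \eqref{eq:phi} below by $e^{-\epsilon|z-z_0|}$, with $\epsilon$ small, and integrate by parts. This bounds $dW(u)$ in $L^2$ on unit discs, and hence also $u$ and $\bar\partial u$. So $u$ is locally bounded in $H^1$, then in every $L^p$, and then in $W^{1,4}$. Polynomials in one variable are included by adding the square of a second variable.

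In general, suppose the $C^0$ bound is known only for $\omega_0$. Replace $X$ by a relatively compact neighborhood of $X_0$, and enlarge $X_0$ slightly. Then (3) holds, and it survives small perturbations of $W$: by the derivative bounds in Subsection \ref{ss:potential}, translates of a sequence of counterexamples would converge to a bounded solution leaving the original $X_0$. On a Stein manifold such perturbations move the critical values freely, so Lemma \ref{lem:generic} makes them generic.
\end{rem}

\subsection{Solitons and fans}

Fix an admissible metric. For $\nu=\nu_{ij}$ write $z=(s+\ii t)\nu$, and put $Y_\nu=\bar\nu Y=\nabla\operatorname{Re}(\nu W)$ and $H_\nu=\operatorname{Im}(\nu W)$. Equation \eqref{eq:main} becomes
\[
\partial_su+J\partial_tu=Y_\nu(u).
\]
A {\bf soliton} from $i$ to $j$ is a solution of $\gamma'=Y_\nu(\gamma)$ running from $x_i$ to $x_j$. We count solitons modulo translation and fix a parametrization of each. The reverse $\bar\gamma(s)=\gamma(-s)$ is a soliton from $j$ to $i$. The solution $\gamma(\nu\cdot z-\sigma)$ of \eqref{eq:main} is called a {\bf wall} with {\bf offset} $\sigma$. A bounded solution which is not an instanton is a gradient line, hence a critical point or a wall.

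The linearization of \eqref{eq:main} is $D_u\xi=\nabla_x\xi+J\nabla_y\xi-\nabla_\xi Y$. At a wall it equals
\begin{equation}\label{eq:A}
D_\gamma=\nu J(\partial_t+A_\gamma),\qquad A_\gamma=-J\nabla_s+\operatorname{Hess}H_\nu .
\end{equation}
The operator $A_\gamma$ is self-adjoint on $L^2(\R)$. It is Fredholm, because the Hessians at $x_i,x_j$ are invertible and anticommute with $J$. We call $\gamma$ {\bf nondegenerate} if $\ker A_\gamma=\R\gamma'$.

A {\bf fan} $\f$ is a cyclic sequence of $N\ge2$ solitons $\gamma_e$ from $i_{e-1}$ to $i_e$, such that the $a_{i_e}$ are the vertices of a convex polygon in counterclockwise order. For $N=2$ the polygon is a segment. Put $\nu_e=\nu_{i_{e-1}i_e}$. A smooth map $u:\C\to X$ {\bf has fan $\f$} if, up to errors which decay exponentially in $|z|$ with three derivatives, it equals a wall $\gamma_e(\nu_e\cdot z-\sigma_e)$ on a cone about each ray $-\ii\nu_e\R_+$, and the constants $x_{i_e}$ between these cones. The offsets are not prescribed. Let $\tilde\M(\f)$ be the space of instantons with fan $\f$, with the $C^\infty_{\rm loc}$ topology, and let $\M(\f)=\tilde\M(\f)/\C$.

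\subsection{The counts and the equation}

Let $\wh D_u$ be the linearization of \eqref{eq:main} with variable offsets; it is defined in \eqref{eq:Dhat}.

\begin{prop}\label{prop:index}
Suppose all solitons are nondegenerate. Then they are finite in number, and every instanton has a fan. There are lines $\oo(\gamma)$, of degrees $d(\gamma)$, and isomorphisms
\[
K_\gamma:\oo(\gamma)\otimes\oo(\bar\gamma)\to\ori(\R),
\]
symmetric under $\gamma\leftrightarrow\bar\gamma$, with the following property. For $u\in\tilde\M(\f)$ the operator $\wh D_u$ is Fredholm, and there is a natural isomorphism $\ori(\wh D_u)\cong\oo(\f):=\bigotimes_e\oo(\gamma_e)$. In particular its index is $d(\f):=\sum_ed(\gamma_e)$.
\end{prop}

An admissible metric is {\bf regular} if all solitons are nondegenerate and $\wh D_u$ is onto for all instantons.

\begin{prop}\label{prop:regular}
There are regular metrics $\omega_0+dd^cf$ with $f$ arbitrarily small in $C^\infty$. For a regular metric, $\M(\f)$ is a manifold of dimension $d(\f)-2$, oriented by any generator of $\oo(\f)$. It is empty if $d(\f)<2$ and finite if $d(\f)=2$.
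\end{prop}

Fix a regular metric. An instanton is {\bf rigid} if $d(\f)=2$. Then $\ker\wh D_u$ is the plane of translations, whose complex orientation defines a generator $\langle u\rangle$ of $\oo(\f)$. Put
\[
\beta(\f)=\sum_{[u]\in\M(\f)}\langle u\rangle\in\oo(\f).
\]

A {\bf decorated web} has on each edge a soliton joining the two adjacent labels. It has a fan $\f_v$ at each vertex and a fan $\f$ at infinity. Since $d(\gamma)+d(\bar\gamma)=1$ and $M_\Gamma$ is onto,
\begin{equation}\label{eq:dim}
d(\f)=\sum_vd(\f_v)-|E|=\sum_v\big(d(\f_v)-2\big)+\dim\ker M_\Gamma .
\end{equation}
If $\Gamma$ is taut, orient $\ker M_\Gamma$ by the translations followed by the dilation. The sequence $0\to\ker M_\Gamma\to\C^V\to\R^E\to0$ then orients $\R^E$. Applying $K$ along the bounded edges gives the {\bf contraction}
\[
\rho_\Gamma:\bigotimes_v\oo(\f_v)\to\oo(\f)\otimes\ori(\R^E)\cong\oo(\f).
\]
A {\bf broken instanton} is a taut decorated web, up to translation and dilation, together with a rigid instanton $[u_v]\in\M(\f_v)$ for each vertex.

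\begin{thm}\label{thm:ends}
For a regular metric and $d(\f)=3$, the ends of the noncompact components of $\M(\f)$ correspond bijectively to the broken instantons with fan $\f$ at infinity. The outward orientation of an end is $\varepsilon\rho_\Gamma(\bigotimes_v\langle u_v\rangle)$, where the sign $\varepsilon$ is the same for all ends.
\end{thm}

There are finitely many broken instantons, and the two ends of a component have opposite outward orientations. This gives \eqref{eq:MC} when $d(\f)=3$. In other degrees every term vanishes by \eqref{eq:dim}. Thus Theorem \ref{thm:main} follows from Propositions \ref{prop:index} and \ref{prop:regular} and Theorem \ref{thm:ends}.

\begin{rem}
Let $R_{ij}$ be the sum of the $\oo(\gamma)$ over the solitons from $i$ to $j$. In the language of \cite{GMW1}, $(R,K)$ is a representation of webs and \eqref{eq:MC} says that $\beta$ is an interior amplitude. For $N=2$ it says that the instantons with two ends define a differential on $R_{ij}$. For $N\ge3$ the taut webs with a bivalent vertex apply this differential to $\beta$. The other taut webs are dual to coarse subdivisions, which give the higher brackets of \cite{KKS}.
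\end{rem}

\section{Compactness}\label{sec:cpt}

In this section the metric is admissible and all solitons are nondegenerate. Constants do not depend on the solution. Choose open balls $U_i\ni x_i$ with disjoint closures, on which
\[
|W-W(x_i)|+\dist(\cdot,x_i)^2\le C|Y|^2 .
\]
Take them so small that $\ov W(\ov U_i)$ misses the segments $[a_j,a_l]$ with $j,l\ne i$. Then a soliton from $j$ to $l$ misses $\ov U_i$. Put $S(u)=u^{-1}(X\setminus\bigcup U_i)$. For a segment or ray $e$, let $\rho_e$ be the distance to its set of endpoints, and put $N_e(\theta)=\{z:\dist(z,e)\le\theta\rho_e(z)\}$. A {\bf local limit} of $u_k$ at $z_k$ is a subsequential limit of $u_k(z_k+\cdot)$.

\begin{prop}\label{prop:structure}
There are finitely many solitons, and there are $C,\kappa,\theta_1>0$ as follows. Each instanton $u$ has a nonempty set $Z(u)$ of at most $C$ points, and at most $C$ segments or rays $e\subset\{\nu_e\cdot z=\sigma_e\}$ labelled by solitons $\gamma_e$, such that:
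\begin{enumerate}
\item[(a)] The endpoints of each $e$ lie within $C$ of $Z(u)$, and $S(u)$ lies within $C$ of $Z(u)\cup\bigcup e$.
\item[(b)] On $N_e(\theta_1)$, the map $u$ is $Ce^{-\kappa\rho_e}$-close in $C^3$ to $\gamma_e(\nu_e\cdot z-\sigma_e)$.
\item[(c)] Two segments or rays belonging to the same pair $\{i,j\}$ have $t$-intervals with disjoint interiors.
\item[(d)] A local limit of instantons $u_k$ at points $z_k\in Z(u_k)$ is an instanton.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:limit}
Every instanton has a fan. Every sequence $u_k\in\tilde\M(\f)$ has a subsequence for which there are decorated webs $\Gamma_k$ of one combinatorial type, with fan $\f$ at infinity and edge lengths tending to infinity, such that:
\begin{enumerate}
\item $u_k(p_{v,k}+\cdot)\to u_v\in\tilde\M(\f_v)$, for points $p_{v,k}$ at bounded distance from the vertices.
\item $S(u_k)$ is at bounded distance from $\Gamma_k$. Estimate (b) holds along each edge, with uniform constants and some offset $\sigma_{e,k}$.
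\item If $e$ is incident to $v$, then $\sigma_{e,k}-\nu_e\cdot p_{v,k}$ tends to the offset $\sigma_{v,e}$ of $u_v$ along $e$.
\end{enumerate}
\end{prop}

\subsection{A potential function}\label{ss:potential}

Bounded solutions have uniformly bounded gradient. Otherwise rescaling gives a nonconstant holomorphic map $\C\to X_0$. Write the K\"ahler form as $\omega=d\lambda$. By Stokes' theorem the area $\alpha(r)$ of the image of $B_r$ satisfies $\alpha^2\le Cr\alpha'$, which cannot hold for all large $r$. By elliptic regularity the set of bounded solutions is therefore compact in $C^\infty_{\rm loc}$.

Applying $dW$ to \eqref{eq:main} gives $(\partial_x+\ii\partial_y)W(u)=|Y(u)|^2$. The right side is real, so there is a function $\varphi:\C\to\R$ with
\begin{equation}\label{eq:phi}
\nabla\varphi=\ov{W(u)},\qquad\Delta\varphi=|Y(u)|^2 .
\end{equation}
This is the stress function used for Allen--Cahn systems in \cite{Smy}. The next two lemmas have analogues in that theory \cite{Bet}. Put $\mathcal E(r)=\int_{B_r(z)}|Y(u)|^2$. By \eqref{eq:phi}, $\mathcal E(r)\le Cr$. A unit disc centered in $S(u)$ contributes a definite amount to $\mathcal E$.

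\begin{lemma}\label{lem:clear}
There is $\epsilon_0>0$ such that, for large $R$, the inequality $\mathcal E(R)\le\epsilon_0R$ implies $z\notin S(u)$. If $u(z)\in U_i$, then $\dist(u(z),x_i)$ and the derivatives of $u$ at $z$ are $O(e^{-c\dist(z,S(u))})$.
\end{lemma}

\begin{proof}
If $\partial B_r(z)$ misses $S(u)$, it is mapped into a single $U_i$, and
\[
\mathcal E(r)\le\int_{\partial B_r(z)}|\nabla\varphi-a_i|\le C\mathcal E'(r).
\]
The other radii in $[R/2,R-1]$ have measure at most $C\mathcal E(R)$. For small $\epsilon_0$ we get $\mathcal E(R/2)\le CRe^{-cR}$, so $z\notin S(u)$. The same bound holds whenever $B_R(z)$ misses $S(u)$, and elliptic estimates give the second claim.
\end{proof}

\begin{lemma}\label{lem:blow}
Let $u_k$ be bounded solutions and $R_k\to\infty$. A subsequence of $\Phi_k(z)=(\varphi_k(R_kz)-\varphi_k(0))/R_k$ converges locally uniformly to a function $\Phi=\max_{i\in I}(a_i\cdot z+c_i)$. If $\nabla\Phi=a_i$ near a compact set $Q$, then $u_k(R_kQ)\subset U_i$ for large $k$.
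\end{lemma}

\begin{proof}
The $\Phi_k$ are uniformly Lipschitz and subharmonic, so a subsequence has a subharmonic limit $\Phi$. Choose a smooth $\Pi:X\to\C$ equal to $a_i$ on $U_i$. On $X_0$ both $|d\Pi|$ and $|\Pi-\ov W|$ are at most $C|Y|^2$. Hence the maps $\Pi(u_k(R_k\,\cdot))$ are bounded in $BV_{\rm loc}$ and differ from $\nabla\Phi_k$ by $O(1/R_k)$ in $L^1_{\rm loc}$. Outside sets of locally vanishing measure they take values in $\{a_i\}$. So $\nabla\Phi$ is a $BV_{\rm loc}$ map with values in $\{a_i\}$.

The derivative of such a map is concentrated on its jump set, with density $(a_j-a_i)\otimes\mathbf n$, where $\mathbf n$ is the unit normal \cite[Chapters 3 and 4]{AFP}. Here this rank one matrix is symmetric with nonnegative trace. So $\Phi$ is convex, and has the stated form. Finally $\Delta\Phi_k\to\Delta\Phi$ as measures, so Lemma \ref{lem:clear} applies on small discs where $\Phi$ is affine.
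\end{proof}

\begin{lemma}\label{lem:mono}
For each $\epsilon>0$ there are $R,R'$ as follows. Call $z$ an {\bf $i$-point} of a bounded solution $u$ if $u(z)\in U_i$ and $\dist(z,S(u))\ge R$.
\begin{enumerate}
\item If $z$ is an $i$-point and $z'$ a $j$-point, then $(a_i-a_j)\cdot(z-z')\ge-\epsilon|z-z'|$.
\item Every point is within $R'$ of an $i$-point for some $i$. Every point of $S(u)$ is within $R'$ of an $i$-point and of a $j$-point, for some $i\ne j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a unit vector $w$ and a number $b$ different from all $a_l\cdot w$. Put $q(r)=(\varphi(z+rw)-\varphi(z))/r$. We claim that $q(r)\ge b$ implies $q(2r)\ge b$ once $r\ge r_0(w,b)$. Otherwise Lemma \ref{lem:blow} gives $\Phi$ with $\Phi(0)=0$, $\Phi(w)\ge b$ and $\Phi(2w)\le2b$. By convexity $\Phi$ has slope $b$ on $[0,2w]$, which is excluded.

Now let $b<a_i\cdot w$ and let $z$ be an $i$-point. If $R$ is large, Lemma \ref{lem:clear} gives $q\ge b$ on $(0,2r_0]$, hence on $(0,\infty)$. Since $\varphi$ is uniformly Lipschitz, finitely many choices of $(w,b)$ give
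\[
\varphi(z')-\varphi(z)\ge a_i\cdot(z'-z)-\tfrac\epsilon2|z'-z|\qquad\text{for all }z'.
\]
Adding this to the same inequality at $z'$ proves (1).

If (2) fails for radii $R'=R_k\to\infty$, apply Lemma \ref{lem:blow} about the offending points. Some open region of $\Phi$ meets the unit disc. If the points lie in $S(u_k)$, then $0$ is on the corner locus, and two regions do. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:structure}}

Choose $\theta\in(0,1/4)$ with $4\theta|a_l-a_i|\le|(a_l-a_i)\cdot\ii\nu_{ij}|$ for all distinct $i,j,l$. Apply Lemma \ref{lem:mono} with $\epsilon$ small compared with $\theta\min|a_i-a_j|$. An {\bf $ij$-point} is a point within $R'$ of both an $i$-point and a $j$-point. Fix $i\ne j$, and use the coordinates $(s,t)$ of $\nu=\nu_{ij}$. By Lemma \ref{lem:mono}(1), any two $ij$-points satisfy
\begin{equation}\label{eq:cone}
|s-s'|\le\tfrac{\theta}{10}|t-t'|+C .
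\end{equation}
Let $I$ be the smallest interval containing their $t$-coordinates. It is closed. Put $r(t)=\dist(t,\R\setminus I)$, which may be infinite.

\subsubsection{The transition layer}

Let $z^\pm=(s^\pm,t^\pm)$ be $ij$-points. Consider the rhombus of points with $t^-<t<t^+$ and $|s-s^\pm|\le\theta|t-t^\pm|$ for both signs. If $z$ is in the rhombus and $l\ne i,j$, then $(a_l-a_i)\cdot(z-z^\pm)\le-c|z-z^\pm|$ for one of the two signs, with $c>\epsilon$. By Lemma \ref{lem:mono}(1), the rhombus contains no $l$-points except within a bounded distance of $z^\pm$.

Suppose $r(t)$ is large. Take $z^\pm$ at the ends of $I$, or arbitrarily far away at an infinite end. Say $t^-$ is the nearer one. The segment $|s-s^-|\le\theta(t-t^-)/2$ at height $t$ lies well inside the rhombus, by \eqref{eq:cone}. So each of its points is within $R'$ of an $i$-point or a $j$-point. By Lemma \ref{lem:mono}(1), only the first can happen at its left end, and only the second at its right end. By connectedness it contains an $ij$-point.

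By \eqref{eq:cone} we can choose a uniformly Lipschitz function $\sigma(t)$ at bounded distance from these points. The disc of radius $\theta r(t)/2$ about $(\sigma(t),t)$ also lies well inside the rhombus, so the points of $S(u)$ in it are $ij$-points. By \eqref{eq:cone} and Lemma \ref{lem:clear}, on the window
\[
J_t=\{|s-\sigma(t)|\le\theta r(t)/4\}
\]
the map $u$ approaches $x_i$ on the left and $x_j$ on the right, with derivatives, at the rate $Ce^{-c|s-\sigma(t)|}$.

\subsubsection{The action}

Note that $H_\nu(x_i)=H_\nu(x_j)$. For $r(t)\ge r_0$, with $r_0$ large, put
\[
\A(t)=\int_{J_t}\big(\lambda(\partial_su)+H_\nu(u)-H_\nu(x_i)\big)ds,\qquad\en(t)=\int_{J_t}|\partial_tu|^2ds .
\]
Then $\A$ is uniformly bounded and $\en$ is uniformly Lipschitz. The equation gives $\omega(\partial_tu,\partial_su)=-|\partial_tu|^2-\partial_tH_\nu(u)$, so
\begin{equation}\label{eq:action}
\A'=-\en+O(e^{-cr}).
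\end{equation}
In particular $\int\en\,dt\le C$.

Cut off $u(\cdot,t)$ near the ends of $J_t$ to get a path $c_t$ from $x_i$ to $x_j$. It satisfies $\|c_t'-Y_\nu(c_t)\|_{L^2}^2\le C(\en+e^{-cr})$. After centering, all such paths form a precompact set in $H^1$. This applies also when $u$ is a wall, so the solitons, being isolated, are finite in number.

It follows that there is $\epsilon_1>0$ such that, if $\en(t)<\epsilon_1$ and $r_0$ is large, $c_t$ is close to a translate $\gamma(\cdot-\sigma_*(t))$ of a soliton. Choose $\sigma_*(t)$ so that $c_t$ is the exponential of a vector field $\xi_t$ which is $L^2$-orthogonal to $\gamma'$. Since $\gamma$ is nondegenerate and is a critical point of the action,
\begin{equation}\label{eq:loj}
\|\xi_t\|_{H^1}^2+|\A(t)-\A(\gamma)|\le C(\en(t)+e^{-cr(t)}).
\end{equation}

\subsubsection{The segments}

Cut $I$ at a maximal $1$-separated subset of $\{r\ge r_0,\ \en\ge\epsilon_1\}$. The number of cuts is uniformly bounded. Put into $Z(u)$ one $ij$-point at the height of each cut and of each finite end of $I$.

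Let $I'$ be one of the resulting intervals, and $r'(t)=\dist(t,\R\setminus I')$. On the interval $r'\ge r_0$, if it is nonempty, \eqref{eq:loj} holds with a single soliton $\gamma$. By \eqref{eq:action}, the bounded function $F=\A-\A(\gamma)$ satisfies
\[
F'\le-c|F|+Ce^{-cr'}.
\]
Integrating from the left end bounds $F$ from above, and integrating from the right end bounds it from below. So $F$ decays exponentially in $r'$. By \eqref{eq:action} and the Lipschitz bound so does $\en$, and hence so do $\xi_t$ and $\partial_tu$. Therefore the oscillation of $\sigma_*$ on unit intervals decays exponentially. Summing a geometric series gives $\sigma_*(t)=\sigma_e+O(e^{-\kappa r'})$ for a constant $\sigma_e$.

Put $e=\{s=\sigma_e,\ t\in I'\}$. The case $I'=\R$ does not occur, since $u$ would be a wall. Doing this for all pairs $\{i,j\}$ gives (a), (c) and, by elliptic estimates, (b).

\subsubsection{Proof of (d)}

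A local limit at $ij$-points meets $\ov U_i$ and $\ov U_j$. If it is not an instanton, it is therefore a wall between $i$ and $j$. At a cut this contradicts $\en\ge\epsilon_1$. At an end of $I$, it gives points of $S(u_k)$ at heights outside $I$, near which $u_k$ misses all $U_l$ with $l\ne i,j$. By Lemma \ref{lem:mono}(2) these are $ij$-points, a contradiction. \qed

\subsection{Proof of Proposition \ref{prop:limit}}

An instanton has at least one ray. Otherwise $S(u)$ is bounded, and then $\mathcal E(r)\to0$ by the divergence theorem and Lemma \ref{lem:clear}, so $u$ is constant. Two rays with the same direction have the same limiting wall by (b), contradicting (c). Between consecutive rays $u$ tends exponentially to a critical point. As we go counterclockwise, the jumps $a_j-a_i$ across the rays add up to zero, and their arguments increase strictly through one turn. So they are the sides of a convex polygon, and $u$ has a fan.

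Given a sequence, pass to a subsequence along which the combinatorial data are constant, and the differences of points of $Z(u_k)$ converge or tend to infinity. Choose a point $p_{v,k}$ in each bounded cluster. By (d), we may assume $u_k(p_{v,k}+\cdot)$ tends to an instanton $u_v$. Discard the segments of bounded length. By (a), (b) and (c), the remaining segments and rays which end in the cluster $v$ correspond bijectively to the solitons in the fan of $u_v$, and (3) holds.

We obtain an abstract graph whose edge constraints are satisfied by $(p_{v,k})$ up to a bounded error. Move the points a bounded distance to satisfy them exactly, and draw the edges. For large $k$ this drawing $\Gamma_k$ is embedded. Indeed, an edge cannot pass at bounded distance from a vertex not incident to it, since by (b) the local limit there would be a wall. Two edges cannot meet far from all vertices, by (b) and (c).

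All angles are at most $\pi$, so the regions are convex. None is a strip, since the rays have distinct directions. Thus each region has connected boundary, and the labels given by its edges agree. So $\Gamma_k$ is a decorated web, and (2) follows from (a) and (b). \qed

\section{Constructing Local Charts}\label{sec:charts}

This section proves Propositions \ref{prop:index} and \ref{prop:regular}. In Subsections \ref{ss:linear}--\ref{ss:lines} all solitons are nondegenerate.

\subsection{A splitting lemma}\label{ss:linear}

Consider operators
\[
P=\partial_x+\ii\partial_y+B:H^1(\C,\C^n)\to L^2(\C,\C^n),
\]
where $B$ is a bounded field of real linear maps. We say that $P$ has a {\bf gap} outside a finite set $Z$ if there are $c,r>0$ such that $\|P\xi\|,\|P^*\xi\|\ge c\|\xi\|$ for all test functions supported at distance at least $r$ from $Z$. Then
\begin{equation}\label{eq:gap}
\|\xi\|_{H^1}\le C\big(\|P\xi\|_{L^2}+\|\xi\|_{L^2(\dist(\cdot,Z)\le r+1)}\big),
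\end{equation}
and likewise for $P^*$. So $P$ is Fredholm. It suffices to check the gap inequalities on discs of one radius $R\gg1/c$. Indeed, a partition $\sum\chi_\alpha^2=1$ subordinate to such discs satisfies $\sum\|P(\chi_\alpha\xi)\|^2\le2\|P\xi\|^2+CR^{-2}\|\xi\|^2$.

We use three models, with $\delta>0$ small.
\begin{enumerate}
\item[(i)] A {\bf mass} is a constant $B$ which is symmetric, antilinear and invertible. For a mass, $\|P\xi\|^2=\|P^*\xi\|^2=\|\nabla\xi\|^2+\|B\xi\|^2$. Masses correspond to nondegenerate complex quadratic forms, so they form a connected set. An example is $B_i=-\operatorname{Hess}L(x_i)$.
\item[(ii)] The operators $e^{\pm\delta t}D_\gamma e^{\mp\delta t}$ are invertible, by \eqref{eq:A} and the spectral theorem.
\item[(iii)] For the same reason, $P_\gamma^{\rm mid}=e^{-\delta|t|}D_\gamma e^{\delta|t|}$ is onto, with kernel spanned by $e^{-\delta|t|}\gamma'$.
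\end{enumerate}

A {\bf bordering} of $P$ is an operator
\[
\R^p\oplus H^1\to L^2\oplus\R^q,\qquad(b,\xi)\mapsto\Big(P\xi+\sum b_j\zeta_j,\ (\langle\xi,\eta_l\rangle)_l\Big),
\]
with $\zeta_j,\eta_l\in L^2$. Every Fredholm $P$ has an invertible bordering, and this identifies $\ori(P)$ with $\ori(\R^q)\otimes\ori(\R^p)^{-1}$. The following is a planar form of the linear gluing of Floer and Hofer \cite{FH}.

\begin{lemma}\label{lem:split}
Let $P_k$ have uniformly bounded coefficients $B_k$ and a uniform gap outside a fixed number of centers $z_{\alpha,k}$, whose mutual distances tend to infinity. Suppose $B_k(z_{\alpha,k}+\cdot)$ converges in $L^2_{\rm loc}$ to the coefficient of an operator $P_\alpha$. Take an invertible bordering of $\bigoplus P_\alpha$. Border $P_k$ by the sums of the translates of its data, allowing errors which tend to zero in $L^2$. For large $k$ this bordering has a uniformly bounded inverse. The resulting isomorphism
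\[
\ori(P_k)\cong\bigotimes_\alpha\ori(P_\alpha)
\]
is, for large $k$, the same for any two choices of bordering.
\end{lemma}

\begin{proof}
Suppose $(b_k,\xi_k)$ has norm one and its image tends to zero. The limit of $b_k$ and the weak limits of $\xi_k(z_{\alpha,k}+\cdot)$ lie in the kernel of the limiting bordering, so they vanish. By Rellich's theorem $\xi_k\to0$ in $L^2$ near the centers, contradicting \eqref{eq:gap}. The same argument applies to the adjoint, which is a bordering of $P_k^*$.

Given two invertible borderings, consider the space of solutions of $P_k\xi+\sum b_j\zeta_j+\sum b_j'\zeta_j'=0$. Both $(b',\langle\xi,\eta\rangle)$ and $(b,\langle\xi,\eta'\rangle)$ are linear coordinates on it. The determinant of the transition matrix compares the two identifications. By the uniform bound and weak convergence, this matrix tends to the corresponding matrix of $\bigoplus P_\alpha$.
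\end{proof}

Since the lemma holds for arbitrary sequences, it holds uniformly in families. So the splitting isomorphism commutes with deformations through such operators. Splitting in two stages gives the same result as splitting at once, because one bordering computes both.

\subsection{The charts}\label{ss:chart}

Let $u$ be a map with fan $\f$. Let $H^l_\delta$ be the space of sections of $u^*TX$ whose derivatives up to order $l$ lie in $e^{-\delta|z|}L^2$. Here $\delta$ is small compared with the decay rate of $u$ and the spectral gaps of the models. As for Allen--Cahn solutions with several ends \cite{DKP}, we add the offsets as parameters.

Choose cutoff functions $\chi_e$ supported in the cones, homogeneous of degree zero outside a disc, and equal to one near the rays there. For small $b\in\R^N$, put
\[
\psi_b(z)=z+\sum_eb_e\chi_e(z)\nu_e .
\]
To $(b,\xi)$ we associate the map $w\circ\psi_b^{-1}$, where $w=\exp_u\xi$. Its offsets are $\sigma_e+b_e$. It solves \eqref{eq:main} exactly when
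\begin{equation}\label{eq:F}
\mathcal F(b,\xi):=dw\,(d\psi_b)^{-1}\partial_x+J\,dw\,(d\psi_b)^{-1}\partial_y-Y(w)
\end{equation}
vanishes. We regard \eqref{eq:F} as a section of $u^*TX$ by parallel transport.

The matrix $(d\psi_b)^{-1}-1$ is supported where some $d\chi_e\ne0$, and there $du$ decays exponentially. Also $H^2_\delta$ embeds in $C^0$ and multiplies $H^1_\delta$. So $\mathcal F$ is a smooth map from a neighborhood of zero in $\R^N\oplus H^2_\delta$ to $H^1_\delta$. Its derivative at zero is
\begin{equation}\label{eq:Dhat}
\wh D_u(b,\xi)=D_u\xi-\sum_eb_e(\partial_x\chi_e+J\partial_y\chi_e)\,\partial_{\nu_e}u .
\end{equation}
By elliptic regularity, it has the same kernel and cokernel as an operator $\R^N\oplus H^1_\delta\to L^2_\delta$.

If $u$ is a solution, \eqref{eq:Dhat} equals $D_u(\xi-\sum b_e\chi_e\partial_{\nu_e}u)$, so its image does not depend on the cutoffs. For an instanton the translation fields $-\partial_pu$, $p\in\C$, span a plane in the kernel, with $b_e=\nu_e\cdot p$. At any zero of $\mathcal F$, the derivative is conjugate to $\wh D$ of the corresponding solution.

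\subsection{Proof of Proposition \ref{prop:index}}\label{ss:lines}

Trivialize $\det TX$. Choose special unitary frames near each $\ov U_i$, and along each soliton a frame which agrees with them near its ends. Use the same frame for $\gamma$ and $\bar\gamma$. Since $\pi_1(SU(n))=\pi_2(SU(n))=0$, the bundle $u^*TX$ has a special unitary frame asymptotic to these, unique up to homotopy. In this frame put $P_u=e^{\delta|z|}D_ue^{-\delta|z|}$. On distant discs it is close to model (ii), or within $O(\delta)$ of model (i). So it has a gap outside the origin, and $\wh D_u$ is Fredholm.

\subsubsection{Flattening}

Fix a mass $B_*$ and paths of masses from each $B_i$ to $B_*$. Outside a large disc let $r$ be the distance to the nearest wall. Between the walls the coefficient of $P_u$ is $B_i+O(\delta)+O(e^{-cr})$, up to a term tending to zero at infinity. For a large constant $\ell$, change it as follows. Keep it where $r\le\ell$. Interpolate linearly to $B_i$ as $r$ goes from $\ell$ to $2\ell$. Follow the path of masses as $r$ goes from $2\ell$ to $3\ell$, and use $B_*$ beyond.

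Replacing $r$ by $\min(r,\tau)$, for $\ell\le\tau\le3\ell$, gives a homotopy from $P_u$ to the new operator. The gap persists if $\ell\gg R$, because on a disc of radius $R$ where anything changes the coefficient is close to a mass. We call this homotopy {\bf flattening}.

Along the ray of $\gamma$, where $t\to-\infty$, the flattened coefficient tends to a translate of a function $B_\gamma(s)$ which equals $B_*$ for $|s|\ge3\ell$. We call this strip a {\bf tube}. Let $P_\gamma$ have coefficient $B_\gamma(s)$ for $t<0$ and $B_*$ for $t>0$. It has a gap outside the origin. Up to a compact operator, the flattened $P_u$ consists of disjoint half-infinite tubes in the background $B_*$. Sliding their ends outwards is again a compact change. So Lemma \ref{lem:split} gives
\begin{equation}\label{eq:factor}
\ori(P_u)\cong\bigotimes_e\ori(P_{\gamma_e}).
\end{equation}
Let $\mathsf N_\gamma=\R\nu$ be the line of displacements of the wall, and define
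\[
\oo(\gamma)=\ori(P_\gamma)\otimes\ori(\mathsf N_\gamma).
\]
Then $\ori(\wh D_u)\cong\oo(\f)$, continuously in $u$ and $\delta$. As $\delta$ decreases, the kernel of $\wh D_u$ can only grow and its cokernel can only shrink. The index is constant, so both are independent of small $\delta$.

\subsubsection{The pairing}

Flatten $P_\gamma^{\rm mid}$, and replace its coefficient by $B_*$ for $|t|\ge\Lambda$. The result is a {\bf finite tube}. It is a compact perturbation of the invertible operator with coefficient $B_*$, so its line is canonically trivial. For large $\Lambda$ it splits into $P_\gamma$, $P_{\bar\gamma}$ and the flattened $P_\gamma^{\rm mid}$. Identify $\mathsf N_\gamma$ with $\ker P_\gamma^{\rm mid}$ by $b\nu\mapsto-be^{-\delta|t|}\gamma'$. We obtain
\begin{equation}\label{eq:tube}
\ori(P_\gamma)\otimes\ori(P_{\bar\gamma})\otimes\ori(\mathsf N_\gamma)\cong\Z .
\end{equation}
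Combine this with the exact sequence $0\to\mathsf N_\gamma\to\mathsf N_\gamma\oplus\mathsf N_{\bar\gamma}\to\R\to0$, whose maps are the diagonal and $(p,p')\mapsto\nu\cdot(p-p')$. This defines $K_\gamma$. Every step is unchanged when $(\gamma,\nu)$ is exchanged with $(\bar\gamma,-\nu)$. Together with Section \ref{sec:cpt}, this proves the proposition. \qed

\subsection{Transversality}

For an open set $O'\subset O$, choose a dense sequence $f_j$ in $C_c^\infty(O')$. Let $\mathcal P(O')$ be the separable Banach space of series $\sum c_jf_j$ with $\sum|c_j|(1+\|f_j\|_{C^j})<\infty$. Varying the K\"ahler form by $dd^cf$ varies $Y$ by a field $\dot Y$, where $\langle\dot Y,\eta\rangle$ is a fixed nonzero multiple of
\[
\operatorname{Hess}f(Y,\eta)+\operatorname{Hess}f(JY,J\eta).
\]
Let $\eta$ be a vector field along a small piece $Q$ of a submanifold of $O'$, and let $\pi$ be the projection to $TX/TQ$. Functions which vanish to second order on $Q$ have arbitrary normal Hessian. So if $\eta$ is $L^2$-orthogonal to $\dot Y$ for all $f$ supported near a point of $Q$, then near that point
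\begin{equation}\label{eq:sym}
\pi(Y)\,\pi(\eta)+\pi(JY)\,\pi(J\eta)=0\qquad\text{in }\operatorname{Sym}^2(TX/TQ).
\end{equation}
The same holds with $Y_\nu$ in place of $Y$.

\subsubsection{Solitons}

Following \cite[\S6.4]{TX}, consider the equation $\gamma'=Y_\nu+hJY_\nu$ for a number $h$ and an $H^1$ path from $x_i$ to $x_j$. Its solutions have $h=0$, because $H_\nu(\gamma)'=h|Y|^2$. Its linearization has index one.

Allow $f\in\mathcal P(O)$ to vary as well. An element of the cokernel is $\eta=J\xi$ with $\xi\in\ker A_\gamma$. The path $\gamma$ is embedded and $\pi(Y_\nu)=0$, so \eqref{eq:sym} gives $\pi(\xi)=0$. Both $\xi$ and $\gamma'$ solve the same linear first order equation, so $\xi=c\gamma'$ with $c$ constant. Varying $h$ gives $c=0$. By the Sard--Smale theorem, all solitons are nondegenerate for generic small $f$.

Fix such a metric. Let $\Sigma$ be the union of the critical points and the images of the solitons. From now on perturb by small $f\in\mathcal P(O\setminus\Sigma)$. This changes neither the solitons nor their linearizations. It creates no new solitons either. Indeed, solitons of nearby metrics cannot break, since no three weights are collinear, and nondegenerate solitons persist uniquely.

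\subsubsection{Complex curves}

\begin{lemma}\label{lem:curves}
For generic small $f\in\mathcal P(O\setminus\Sigma)$, no germ of a complex curve in $O\setminus\Sigma$ is everywhere tangent to $Y$.
\end{lemma}

\begin{proof}
Take holomorphic coordinates $(w,y)\in\C\times\C^{n-1}$ with $dw=dW$, and a K\"ahler potential $G$. The line $\C Y$ is orthogonal to $\ker dW$. So it is spanned by $\mathsf Z=\partial_w+\alpha^j\partial_{y_j}$, where $G_{w\bar y_l}+\alpha^jG_{y_j\bar y_l}=0$. A curve tangent to it is a holomorphic graph with $y'=\alpha$. On that curve
\[
\ov{\mathsf Z}\alpha=\ov{\mathsf Z}{}^2\alpha=\ov{\mathsf Z}{}^3\alpha=0 .
\]
Center the coordinates at a given point, and vary $G$ by $2\operatorname{Re}(w\bar w^k\sum c_l\bar y_l)$ with $k=1,2,3$. The variation of $\alpha$ is $-\bar w^k(G_{y\bar y})^{-1}c$. At the center this leaves $\ov{\mathsf Z}{}^j\alpha$ fixed for $j<k$, and varies $\ov{\mathsf Z}{}^k\alpha$ arbitrarily. So for generic $f$ these $6(n-1)$ real equations are transverse, in each of countably many charts. Since $6(n-1)>2n$, they have no solution.
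\end{proof}

\subsubsection{Injective points}

The next lemma plays the role of the results on regular points in \cite{FHS}. We use unique continuation for inequalities $|\bar\partial\xi|\le C|\xi|$, as in that paper.

\begin{lemma}\label{lem:inj}
For $f$ as in Lemma \ref{lem:curves}, every instanton $u$ embeds some disc $D$ as a totally real surface in $O\setminus\Sigma$, with $D=u^{-1}(U)$ for an open set $U\subset X$.
\end{lemma}

\begin{proof}
Suppose $du$ has rank one on an open set. Locally $u=c\circ h$ for an embedded curve $c$ and a real function $h$. By \eqref{eq:main}, $\nabla h=(G_1(h),G_2(h))$ for some functions $G_1,G_2$. Equality of mixed derivatives gives $G_1'G_2=G_2'G_1$, so $\nabla h$ has constant direction. Hence $\partial_pu=0$ on an open set for some $p\ne0$. This also holds if the rank is zero. By unique continuation $\partial_pu\equiv0$, which is excluded.

So $u$ is an immersion on an open dense set. If its tangent planes were complex on an open subset, they would contain $Y$. Therefore $u$ is a totally real immersion into $O\setminus\Sigma$ on a nonempty open set. Because $u$ has a fan, it is proper over $X\setminus\Sigma$.

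Take $z_0$ in this set, and a projection $\mathrm{pr}$ from a neighborhood of $u(z_0)$ to $\R^2$ such that $\mathrm{pr}\circ u$ is a local diffeomorphism at $z_0$. Move $z_0$ slightly so that its image is a regular value of $\mathrm{pr}\circ u$. Then $u^{-1}(u(z_0))$ is a finite set $\{z_0,\dots,z_r\}$. For $z$ near $z_0$, any other preimage of $u(z)$ is one of the points $\phi_l(z)$, $1\le l\le r$. Here $\phi_l$ is the local diffeomorphism with $\phi_l(z_0)=z_l$ and $\mathrm{pr}\circ u\circ\phi_l=\mathrm{pr}\circ u$.

Suppose $u\circ\phi_l=u$ on an open set. Comparing \eqref{eq:main} at $z$ and at $\phi_l(z)$ gives
\[
du(\Lambda\partial_x)+J\,du(\Lambda\partial_y)=0,\qquad\Lambda=(d\phi_l)^{-1}-1 .
\]
Total reality forces $\Lambda=0$. So $\phi_l$ is locally a nonzero translation, and $u$ is periodic by unique continuation. This contradicts properness. Hence the closed sets $\{u\circ\phi_l=u\}$ are nowhere dense, and we take $D$ around a point outside them.
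\end{proof}

\subsubsection{Instantons}

Let $f$ and $u$ be as in Lemma \ref{lem:inj}. Suppose $\eta\in e^{\delta|z|}L^2$ is orthogonal to the image of $\wh D_u$ and to all $\dot Y(u)$. Then $D_u^*\eta=0$, and \eqref{eq:sym} holds on $D$.

The vectors $\pi(Y)=\pi(J\partial_yu)$ and $\pi(JY)=\pi(J\partial_xu)$ are independent. By unique factorization in the symmetric algebra, $\pi(\eta)=c\,\pi(JY)$ and $\pi(J\eta)=-c\,\pi(Y)$ for a real function $c$. So $\eta-cJY$ and its image under $J$ are both tangent to $u(D)$. Thus $\eta=cJY$ on $D$.

For any map $w$ we have $dH(\partial_xw+J\partial_yw-Y)=\partial_xH(w)+\partial_yL(w)$. Linearizing at $u$ gives
\[
\langle JY,D_u\xi\rangle=\partial_x\langle JY,\xi\rangle+\partial_y\langle Y,\xi\rangle,\qquad\text{hence}\qquad D_u^*(cJY)=-(\partial_xc)JY-(\partial_yc)Y .
\]
So $c$ is constant on $D$, and $\eta=cJY$ everywhere by unique continuation. Finally, let $\gamma_e$ run from $i$ to $j$. By \eqref{eq:phi} and Stokes' theorem,
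\[
\int_\C\langle JY,(\partial_x\chi_e+J\partial_y\chi_e)\partial_{\nu_e}u\rangle=-\int_\C d\chi_e\wedge d(\partial_{\nu_e}\varphi)=-|a_j-a_i| .
\]
Hence $c=0$, and the linearization in $(f,b,\xi)$ is onto.

Every instanton lies in one of countably many charts \eqref{eq:F}, with $\delta$ rational. In each chart, apply the Sard--Smale theorem to the part of the universal zero set where this linearization is onto. Intersecting the resulting residual sets with that of Lemma \ref{lem:curves} gives regular metrics.

\subsection{Proof of Proposition \ref{prop:regular}}

Let the metric be regular. Translations lie in $\ker\wh D_u$, so every instanton has $d(\f)\ge2$. By \eqref{eq:dim}, if the web in Proposition \ref{prop:limit} has more than one vertex, then $d(\f_v)<d(\f)$ for all $v$.

Suppose $u_k\to u$ in $\tilde\M(\f)$. Local limits away from the vertices are walls or constants. So $u$ is a translate of some $u_v$, and there is only one vertex. It follows that the offsets converge and the exponential estimates are uniform. Hence $u_k\to u$ in the chart of Subsection \ref{ss:chart}. By the implicit function theorem, $\tilde\M(\f)$ is a manifold with tangent spaces $\ker\wh D_u$. The charts are smoothly compatible, since point evaluations are smooth in each chart and provide local coordinates.

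The same argument shows that translations act properly. So they act freely, and $\M(\f)$ is a manifold. We orient it by putting the translations first. If $d(\f)=2$, every sequence has a limit with one vertex, so $\M(\f)$ is compact. \qed

\section{Gluing}\label{sec:glue}

We now prove Theorem \ref{thm:ends}. Let $d(\f)=3$. Consider a sequence in $\M(\f)$ with no convergent subsequence. The web in Proposition \ref{prop:limit} has at least two vertices. By \eqref{eq:dim} it is taut and all $u_v$ are rigid. We then say that the subsequence {\bf converges} to the broken instanton $\mathbf u=(\Gamma,([u_v]))$. This limit is unique, because the $u_v$ are precisely the local limits which are instantons, and their positions determine $\Gamma$.

\begin{prop}\label{prop:glue}
For each broken instanton $\mathbf u$ there is a continuous path $T\mapsto[u_T]\in\M(\f)$, defined for large $T$, with the following properties.
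\begin{enumerate}
\item The path is proper, and its only limit as $T\to\infty$ is $\mathbf u$.
\item If $[u_k]$ converges to $\mathbf u$, then $[u_k]=[u_{T_k}]$ for large $k$, with $T_k\to\infty$.
\end{enumerate}
\end{prop}

This gives the bijection in Theorem \ref{thm:ends}. A proper path in a one-manifold runs out along one end and covers a neighborhood of it. Different broken instantons give different ends by (1), and every end occurs by (2).

\subsection{Pregluing}

Let $q_v$ be the positions of the vertices of $\Gamma$. Choose two vertices $v_0,v_1$, and assume $q_{v_0}=0$. Choose a normal $\nu_e$ for each edge. Since $M_\Gamma$ is onto, we can translate the $u_v$ so that $\sigma_{v,e}=\sigma_{v',e}$ at the two ends of every bounded edge. The maps $u_v(\cdot-Tq_v)$ then share their walls, whose offsets are
\[
\sigma_e(T)=\sigma_{v,e}+T\nu_e\cdot q_v .
\]

Choose a small $\theta$ such that the sets $N_e(\theta)$ meet only at vertices. Choose cutoffs $\chi_e^0$ on the complement of the vertices, supported in $N_e(\theta)$ and equal to one on $N_e(\theta/2)$. Take them homogeneous of degree zero near the vertices and at infinity. From now on $\rho_e$ refers to the edge $Te$, and $\rho$ is the distance to the vertices of $T\Gamma$. Let $\chi_e(z)$ be $\chi_e^0(z/T)$, cut off on discs of a large fixed radius about these vertices. Put
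\[
d_T=\rho+\sum_e\chi_e^0(\cdot/T)\,(\rho_e-\rho).
\]
This function is Lipschitz uniformly in $T$, and $\rho\le d_T\le C\rho$. It equals $\rho_e$ along $Te$. We define $H^l_\delta$ using the weight $e^{\delta d_T}$.

Define a model map away from the vertices. It is the wall with offset $\sigma_e(T)$ where $\chi_e=1$, and $x_i$ on the part of region $i$ outside all the supports. In between we interpolate along geodesics. For a small fixed $\epsilon$, let $\bar u_T$ equal $u_v(\cdot-Tq_v)$ on $B_{\epsilon T}(Tq_v)$, and the model map where $\rho\ge2\epsilon T$, again with interpolation. The map $\bar u_T$ solves \eqref{eq:main} where $\rho\le\epsilon T$. Elsewhere the error and its derivative are $O(e^{-\kappa\rho})$, for some $\kappa>0$. There are finitely many broken instantons, so we may fix $\delta$ small enough for all of them. In particular $\delta d_T\le\kappa\rho/2$.

Define $\mathcal F_T(b,\xi)$ by \eqref{eq:F} at $\bar u_T$, now with one parameter $b_e$ for every edge, bounded or not. Then
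\begin{equation}\label{eq:error}
\|\mathcal F_T(0,0)\|_{H^1_\delta}\to0\qquad\text{as }T\to\infty .
\end{equation}
On the support of $d\chi_e$ we have $d\bar u_T=O(e^{-\kappa\rho})$, and the weight is at least one. So the second derivatives of $\mathcal F_T$ are bounded on a fixed ball, uniformly in $T$.

\subsection{Normalization conditions and exact solutions}

Choose compactly supported vector fields $\eta_1,\eta_2$ along $u_{v_0}$ and $\eta_3$ along $u_{v_1}$ such that, in $L^2$,
\[
\big(\langle-\partial_pu_{v_0},\eta_1\rangle,\langle-\partial_pu_{v_0},\eta_2\rangle\big)=p\quad(p\in\R^2),\qquad\langle-\partial_{q_{v_1}}u_{v_1},\eta_3\rangle=1 .
\]
Translate them to the vertices of $T\Gamma$. We may assume that all $\chi_e$ vanish on their supports. For $e\in E$ let $m_e$ be the midpoint of $Te$. Choose a compactly supported field $\eta_e$ along the wall with $\langle-\gamma_e',\eta_e\rangle=1$, and translate it to $m_e$. We impose
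\begin{equation}\label{eq:norm}
n_l(\xi):=\langle\xi,\eta_l\rangle=0\quad(l=1,2,3),\qquad n_e(\xi):=e^{\delta d_T(m_e)}\langle\xi,\eta_e\rangle=0\quad(e\in E).
\end{equation}
The first three conditions fix the position and size of the web. The others prevent $\xi$ from imitating a change of $b_e$.

\begin{lemma}\label{lem:inverse}
For large $T$, the derivative at zero of $(\mathcal F_T,(n_e),(n_l))$ has a uniformly bounded inverse.
\end{lemma}

\begin{proof}
The frames of the $u_v$ patch to a frame along $\bar u_T$. Put $P_T=e^{\delta d_T}D_{\bar u_T}e^{-\delta d_T}$. By models (i) and (ii), it has a uniform gap outside the vertices and midpoints. Its limits there are $P_{u_v}$ and $P_{\gamma_e}^{\rm mid}$. The derivative in question is a bordering of $P_T$. Its columns are $O(e^{-\kappa\rho/2})$ and converge near the vertices. By Lemma \ref{lem:split} and elliptic regularity, it suffices to invert the limiting bordering.

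The operator $P_{u_v}$ has index two minus the valence of $v$, and each $P^{\rm mid}_{\gamma_e}$ has index one. If $\Gamma$ has $N$ rays, there are $|E|+N$ columns and $|E|+3$ rows. So the total index is
\[
(2|V|-2|E|-N)+|E|+(|E|+N)-(|E|+3)=2|V|-|E|-3=0 .
\]

Consider an element of the kernel. Its midpoint components vanish, by model (iii) and the conditions $n_e$. Its component at $v$, together with the $b_e$ of the incident edges, lies in $\ker\wh D_{u_v}$. So it is a translation field $-\partial_{p_v}u_v$, with $b_e=\nu_e\cdot p_v$. The two ends of an edge share $b_e$, so $M_\Gamma(p)=0$. As $\Gamma$ is taut, $p_v=p_0+\tau q_v$. Now $n_1,n_2$ give $p_0=0$, and $n_3$ gives $\tau=0$.
\end{proof}

By \eqref{eq:error} and the inverse function theorem, there is $\epsilon_2>0$ such that, for large $T$, the equations $\mathcal F_T=0$ and \eqref{eq:norm} have a unique solution $(b_T,\xi_T)$ of norm at most $\epsilon_2$. Its norm tends to zero. Put
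\[
u_T=(\exp_{\bar u_T}\xi_T)\circ\psi_{b_T}^{-1}\in\tilde\M(\f).
\]

\subsection{Proof of Proposition \ref{prop:glue}}

\subsubsection{Continuity and properness}

Let $T_k\to T$. The pregluing data converge locally uniformly. A subsequence of $(b_{T_k},\xi_{T_k})$ converges locally to a solution of the equations at $T$, whose norm is at most $\epsilon_2$ by Fatou's lemma. By uniqueness $u_{T_k}\to u_T$.

As $T\to\infty$, the local limit of $u_T$ at $Tq_v$ is $u_v$. Away from these points all local limits are walls or constants. None of them lies in $\tilde\M(\f)$. This proves (1).

\subsubsection{Surjectivity}

Let $[u_k]$ converge to $\mathbf u$. Choose the points $p_{v,k}$ so that the limits are our representatives $u_v$. Their offsets match, so Proposition \ref{prop:limit}(3) gives $M_\Gamma((p_{v,k})_v)\to0$. After translating $u_k$, we therefore have $p_{v,k}=T_kq_v+o(1)$ with $T_k\to\infty$.

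For $(p,\tau)\in\C\times\R$ near zero, pair the fields $\exp_{u_v}^{-1}u_k(p+(T_k+\tau)q_v+\cdot)$, for $v=v_0,v_1$, with $\eta_1,\eta_2,\eta_3$. This gives maps to $\R^3$. They converge in $C^1$ to a map which vanishes at zero and has invertible derivative there. So we can translate $u_k$ by $o(1)$, and change $T_k$ by $o(1)$, to make these three pairings vanish.

Now $b_e^0:=\sigma_{e,k}-\sigma_e(T_k)\to0$. For a ray put $b_e=b_e^0$. For $e\in E$, estimate (b) and the intermediate value theorem give a number
\[
b_e=b_e^0+O(e^{-\kappa\rho_e(m_e)})
\]
for which $\exp_{\bar u_{T_k}}^{-1}u_k(\cdot+b_e\nu_e)$ is orthogonal to $\eta_e$.

Write $u_k\circ\psi_b=\exp_{\bar u_{T_k}}\xi_k$. By Proposition \ref{prop:limit}(2) and Lemma \ref{lem:clear}, $\xi_k$ and its first two derivatives are $O(e^{-\kappa'\rho})$. Here $\kappa'>0$ depends only on the metric and the pregluing data, so we may assume $\delta d_T\le\kappa'\rho/2$. Also $\xi_k\to0$ on discs of any fixed radius about the vertices. Hence $\|\xi_k\|_{H^2_\delta}\to0$. The pair $(b,\xi_k)$ solves $\mathcal F_{T_k}=0$ and \eqref{eq:norm}. By uniqueness $u_k=u_{T_k}$. \qed

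\subsection{Orientation of the boundary}

The map $\bar u_T$ has fan $\f$, so \eqref{eq:factor} applies to it. The weights $d_T$ and $|z|$ differ by a bounded function, and the linear homotopy between them preserves the gap at infinity. We thus identify $\ori(P_T)$ with the product of the $\ori(P_{\gamma_e})$ over the rays.

\begin{lemma}\label{lem:coherent}
This identification equals the following composite. First split
\[
\ori(P_T)\cong\bigotimes_{v\in V}\ori(P_{u_v})\otimes\bigotimes_{e\in E}\ori(\mathsf N_{\gamma_e}).
\]
Then apply \eqref{eq:factor} at each vertex, and \eqref{eq:tube} on each bounded edge.
\end{lemma}

\begin{proof}
Flatten $P_T$ along all its walls, outside fixed discs about the vertices. Then deform the coefficient linearly to one made of exact tubes in the background $B_*$, ending at a large fixed distance from the vertices. There is a finite tube for each $e\in E$ and a half-infinite tube for each ray. These homotopies keep a uniform gap outside the vertices and midpoints, so they commute with splitting. Near each vertex they are the homotopies which define \eqref{eq:factor}. Hence the composite is computed by splitting the new operator at all ends and midpoints of tubes, and applying \eqref{eq:tube}.

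Next shorten each finite tube about its midpoint to a large fixed length, and slide the half-infinite tubes outwards. All centers stay far apart, so the splitting is unchanged. The finite tubes are now at distance at least $cT$ from all other tubes, and we may regard each as a single center. Splitting in two stages shows that applying \eqref{eq:tube} amounts to deforming these tubes linearly to $B_*$.

Only the half-infinite tubes remain. Every step after flattening was a compact perturbation. So the whole path is one of those which define \eqref{eq:factor} for $\bar u_T$.
\end{proof}

By Lemma \ref{lem:inverse}, the functions $n_1,n_2,n_3$ are local coordinates on $\tilde\M(\f)$ near $u_T$. We compute the generator of $\oo(\f)$ which they define. The derivative in that lemma stays invertible on the segment from $0$ to $(b_T,\xi_T)$. So we may work at $\bar u_T$, and then pass to the limiting bordering by splitting.

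Before the limit, the row $n_e$ cancels the parameter $b_e$ of a bounded edge. Indeed, in the variable $\xi'=\xi-\sum_{e\in E}b_e\chi_e\partial_{\nu_e}\bar u_T$, it is a positive multiple of $\langle\xi',\eta_e\rangle-b_e$. In the limit, the same row cancels $\ker P^{\rm mid}_{\gamma_e}=\mathsf N_{\gamma_e}$. These two cancellations differ by a sign which is the same for every edge. Since $|E|=2|V|-3$ is odd, together they contribute a sign $\varepsilon$ which does not depend on $\Gamma$.

What remains in the limit is $\bigoplus_v\wh D_{u_v}$, with the two offsets of each bounded edge set equal. Its kernel is
\[
\ker M_\Gamma\subset\C^V=\bigoplus_v\ker\wh D_{u_v}.
\]
On the vector $p_v=p_0+\tau q_v$ we have $(n_1,n_2)=p_0$, and $n_3-\tau$ is linear in $p_0$. So the coordinates orient $\ker M_\Gamma$ by the translations followed by the dilation. Setting two offsets equal is described by the exact sequence used to define $K$, and the quotient maps of these sequences restrict to $M_\Gamma$ on $\C^V$. By Lemma \ref{lem:coherent}, the coordinates therefore define the generator $\varepsilon\rho_\Gamma(\bigotimes_v\langle u_v\rangle)$.

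It remains to see that this orientation points outwards. The set $n_1=n_2=0$ is a slice for the translations, and $n_3$ is a positive coordinate on it. The solutions $u_{T'}$, for $T'$ near $T$, lie in this slice because $q_{v_0}=0$. The function
\[
\tau\mapsto\big\langle\exp_{u_{v_1}}^{-1}u_{T'}(\tau q_{v_1}+\cdot),\ \eta_3\big\rangle
\]
vanishes at $\tau=T'$ and has derivative close to $-1$. Its value at $\tau=T$ is $n_3(u_{T'})$, which is thus positive for $T'>T$. So the positive direction is that of increasing $T$. This completes the proofs of Theorems \ref{thm:ends} and \ref{thm:main}. \qed

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco, and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{Bet} F. Bethuel, \emph{Asymptotics for 2-dimensional vectorial Allen--Cahn systems}, Acta Math. \textbf{234} (2025), 189--314.

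\bibitem{DKP} M. del Pino, M. Kowalczyk, and F. Pacard, \emph{Moduli space theory for the Allen--Cahn equation in the plane}, Trans. Amer. Math. Soc. \textbf{365} (2013), 721--766.

\bibitem{DR} A. Doan and S. Rezchikov, \emph{Holomorphic Floer theory and the Fueter equation}, arXiv:2210.12047.

\bibitem{FJR} H. Fan, T. Jarvis, and Y. Ruan, \emph{The Witten equation and its virtual fundamental cycle}, arXiv:0712.4025.

\bibitem{FH} A. Floer and H. Hofer, \emph{Coherent orientations for periodic orbit problems in symplectic geometry}, Math. Z. \textbf{212} (1993), 13--38.

\bibitem{FHS} A. Floer, H. Hofer, and D. Salamon, \emph{Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. \textbf{80} (1995), 251--292.

\bibitem{GMW1} D. Gaiotto, G. Moore, and E. Witten, \emph{Algebra of the infrared: string field theoretic structures in massive $\mathcal N=(2,2)$ field theory in two dimensions}, arXiv:1506.04087.

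\bibitem{GMW2} D. Gaiotto, G. Moore, and E. Witten, \emph{An introduction to the web-based formalism}, arXiv:1506.04086.

\bibitem{Hay} A. Haydys, \emph{Fukaya--Seidel category and gauge theory}, J. Symplectic Geom. \textbf{13} (2015), 151--207.

\bibitem{KKS} M. Kapranov, M. Kontsevich, and Y. Soibelman, \emph{Algebra of the infrared and secondary polytopes}, Adv. Math. \textbf{300} (2016), 616--671.

\bibitem{KSS} M. Kapranov, Y. Soibelman, and L. Soukhanov, \emph{Perverse schobers and the algebra of the infrared}, arXiv:2011.00845.

\bibitem{KM} A. Khan and G. Moore, \emph{Categorical wall-crossing in Landau--Ginzburg models}, arXiv:2010.11837.

\bibitem{Li} L. Li, \emph{Algebra of the infrared with elliptic curve-valued potential}, arXiv:2607.04039.

\bibitem{Smy} P. Smyrnelis, \emph{Gradient estimates for semilinear elliptic systems and other related results}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{145} (2015), 1313--1330.

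\bibitem{TX} G. Tian and G. Xu, \emph{A wall-crossing formula and the invariance of GLSM correlation functions}, arXiv:1905.05032.

\bibitem{Wang} D. Wang, \emph{The complex gradient flow equation and Seidel's spectral sequence}, arXiv:2209.02810.

\bibitem{Whi} W. Whiteley, \emph{A matroid on hypergraphs, with applications in scene analysis and geometry}, Discrete Comput. Geom. \textbf{4} (1989), 75--95.

\end{thebibliography}

\end{document}
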